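\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2cm,right=2cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\HH{\mathbb H}
\def\O{\Omega}
\def\k{\kappa}
\def\ep{\epsilon}
\def\n{\mathbf n}
\def\e{\mathbf e}
\def\cR{\mathcal R}
\def\ov{\overline}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title[Smooth extension of biholomorphisms]{Smooth extension of biholomorphisms between pseudoconvex domains in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every biholomorphism between bounded pseudoconvex domains in $\C^2$ with $\mathcal C^\infty$-smooth boundaries extends to a diffeomorphism of their closures. Neither finite type nor regularity of the Bergman projection is assumed. In arbitrary dimension the same conclusion holds for every biholomorphism that extends continuously.
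\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the interest in boundary estimates of invariant metrics comes from the extension problem for biholomorphic maps. On strongly pseudoconvex domains both subjects are well understood. Balogh and Bonk \cite{BB} found the Kobayashi distance $k_\O$ up to a bounded error, and Kosi\'nski, Nikolov and \"Okten \cite{KNO} found $e^{k_\O}-1$ up to a bounded factor. Fefferman \cite{Fef} proved in 1974 that biholomorphisms between such domains, with smooth boundaries, extend to diffeomorphisms of the closures.

Whether Fefferman's theorem holds for all bounded pseudoconvex domains with smooth boundary has remained open, to our knowledge even in $\C^2$. Bell and Ligocka \cite{BL,Bel1} showed that global regularity of the Bergman projection (Condition R) suffices. However, Christ \cite{Chr}, building on work of Barrett \cite{Bar2}, showed that Condition R fails on the worm domains in $\C^2$.

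This paper answers the question in $\C^2$. The proof has two independent parts. The first, valid in all dimensions, passes from continuity to smoothness. It combines Kohn's weighted estimates with a localization by Gaussian multipliers.

The second part proves continuity in $\C^2$. We pull back the unit normal field of the target domain. After multiplication by a positive factor, which accounts for the winding of the boundary, this field is almost holomorphic. A reflection argument shows that it is almost a polynomial along suitable normal lines. This controls the derivative of the inverse map, provided that the factor is not too large. The factor can be large only if the map turns normal directions into tangential ones, or if it acts on the normal variable like $\zeta\mapsto1/\zeta$. We exclude both possibilities using estimates of the Kobayashi--Royden metric that do not depend on the type.

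Section~\ref{defs} fixes the notation. The results are stated in Section~\ref{results} and compared with earlier work in Section~\ref{appl}. Section~\ref{prelim} contains the metric estimates. The first part of the proof is in Section~\ref{smooth}, and the second occupies Sections~\ref{refl}--\ref{end}.

\section{Basic definitions}\label{defs}

Throughout, $\O$ and $\O'$ are bounded pseudoconvex domains in $\C^N$ with $\mathcal C^\infty$-smooth boundaries, $F:\O\to\O'$ is a biholomorphism, $G=F^{-1}$ and $u=\det DF$. A prime marks an object attached to $\O'$. When such an object is regarded as a function on $\O$, it is evaluated at $F(z)$. A dot denotes the derivative of a map of one variable. We write $\D$ for the unit disc and $\HH$ for the right half-plane. The symbols $\lesssim$ and $\sim$ denote inequality and equality up to constant factors.

The Kobayashi--Royden metric is
$$\k(X)=\k(z;X)=\inf\{|a|:\varphi\in\mathcal O(\D,\O),\ \varphi(0)=z,\ a\dot\varphi(0)=X\}.$$
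Let $\delta$ be a smooth function that is positive on $\O$ and equals the signed boundary distance near $\partial\O$.

Let $N=2$. Near $\partial\O$ we have the inner unit normal $\n=2(\delta_{\bar z_1},\delta_{\bar z_2})$ and the unit complex tangent $\e=(-\bar\n_2,\bar\n_1)$. We put
$$X^\n=\langle X,\n\rangle=2\partial\delta(X),\qquad X^\e=\langle X,\e\rangle,\qquad \tau(z)=1/\k(z;\e).$$
Let $H(X,Z)=\sum\delta_{z_j\bar z_k}X_j\bar Z_k$. The Levi form $L(z)\ge0$ is the value of $-H(\e,\e)$ at the boundary point nearest to $z$. Thus $H(\e,\e)=-L+O(\delta)$. Since $L$ is smooth and nonnegative, $\sqrt L$ is Lipschitz. Finally, we define the $(0,1)$-form $\beta$ and the real form $\alpha$ by
$$\beta(X)=-2H(\n,X),\qquad\alpha=\beta+\bar\beta.$$
Differentiating $|\n|^2=1$ gives $\langle\bar\partial\n,\n\rangle=\beta$.

\section{Statement of the results}\label{results}

\begin{thm}\label{main}
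Every biholomorphism $F:\O\to\O'$ between bounded pseudoconvex domains in $\C^2$ with $\mathcal C^\infty$-smooth boundaries extends to a $\mathcal C^\infty$-diffeomorphism $\ov\O\to\ov{\O'}$.
\end{thm}

This is a consequence of the next two statements.

\begin{thm}\label{cont}
Let $F:\O\to\O'$ be a biholomorphism between bounded pseudoconvex domains in $\C^N$ with $\mathcal C^\infty$-smooth boundaries. If $F$ extends continuously to $\ov\O$, then it extends to a $\mathcal C^\infty$-diffeomorphism $\ov\O\to\ov{\O'}$.
\end{thm}

\begin{prop}\label{holder}
If $N=2$, then $F$ and $G$ are H\"older continuous up to the boundary.
\end{prop}

For $N\ge3$ we do not know whether the continuity assumed in Theorem~\ref{cont} is automatic.

\section{Applications, and relationship to previous work}\label{appl}

Theorem~\ref{main} has the following immediate consequence.

\begin{cor}
If $N=2$, then $\delta'\sim\delta$, and the boundaries of $\O$ and $\O'$ are smoothly CR-equivalent. Every automorphism of $\O$ is a diffeomorphism of $\ov\O$.
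\end{cor}

An isometry between proper geodesic Gromov hyperbolic spaces extends to their Gromov compactifications. Hence Theorem~\ref{cont} turns the metric approach of \cite{BB} into a method for proving smooth extension.

\begin{cor}
Let $N$ be arbitrary. Suppose that the Kobayashi distances of $\O$ and $\O'$ are complete and Gromov hyperbolic, and that the identity maps extend to homeomorphisms of the Gromov compactifications onto the Euclidean closures. Then $F$ extends to a diffeomorphism of the closures.
\end{cor}

Smooth extension was known when one of the domains satisfies Condition R \cite{Bel1}. This covers domains of finite type \cite{Cat1} and domains with a plurisubharmonic defining function \cite{BS1}. The real-analytic case in $\C^2$ is settled in \cite{DP}, without pseudoconvexity. The passage from H\"older continuity to smoothness was studied by Lempert \cite{Lem}; Theorem~\ref{cont} needs no modulus of continuity. For domains in complex manifolds, smooth extension can fail \cite{Bar1}.

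Several of our tools have classical models. Lemma~\ref{disc} is related to the normal estimates of \cite{Fu,PZ}; see also \cite{Edi} for recent results on completeness. Lemma~\ref{gauge} is a quantitative form of the fact that $\alpha$ is closed along complex curves in the boundary \cite{BF,BS2}. Lemma~\ref{radius} is a version, without finite type and with a small loss, of Catlin's estimate \cite{Cat2}, and it uses the balls of \cite{NSW}. The reflection in Section~\ref{refl} is in the tradition of Lewy, Pinchuk and \cite{NWY}.

\section{Preliminaries}\label{prelim}

\subsection{Known results}
We use the following facts.

\begin{enumerate}
\item[(F1)] \cite{DF1} For some $\eta\in(0,1)$ there is a plurisubharmonic function $\varrho$ on $\O$ with $-\varrho\sim\delta^\eta$. By the Hopf lemma, after decreasing $\eta$, we have $\delta^{1/\eta}\lesssim\delta'\lesssim\delta^\eta$.
\item[(F2)] \cite{Koh}, \cite[Chapter 5]{Str} For every $m$ there is $t_0>0$ such that the Bergman projection with weight $e^{-t_0|z|^2}$ is bounded on the Sobolev space $W^m(\O)$.
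\item[(F3)] \cite{Bel1} For every $m$ there is $k$ with the following property. For each entire function $h$ there is $\Phi\in W^m(\O)$ such that $\|\Phi\|_{W^m}\lesssim\|h\|_{\mathcal C^k(\ov{\O'})}$ and $u\cdot h\circ F-\Phi$ is orthogonal to all holomorphic functions in $L^2(\O)$.
\item[(F4)] \cite{BC,DF2} Let $u$ and $f$ be holomorphic on $\O$, with $f$ bounded and $uf^k\in\mathcal C^\infty(\ov\O)$ for all $k\ge0$. If $u$ vanishes to finite order at every boundary point, then $f\in\mathcal C^\infty(\ov\O)$.
\item[(F5)] \cite{Bel2} $F$ extends smoothly to the boundary near every strongly pseudoconvex point of $\partial\O$.
\end{enumerate}

\subsection{Orders of magnitude}
We work with sequences of points, maps and numbers, and we omit the index. All limits are taken along a fixed nonprincipal ultrafilter. Given a sequence $\ep\to0$, we write
$$A\preceq B\ \text{ if }A\le\ep^{-\theta}B\text{ for every }\theta>0,\qquad A\ll B\ \text{ if }A\le\ep^{\theta}B\text{ for some }\theta>0,$$
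the inequalities being required for almost all indices. We write $A\approx B$ if $A\preceq B\preceq A$. For positive $A,B$, exactly one of $A\ll B$ and $B\preceq A$ holds. A point is \emph{of finite order} if $\ep^C\le\delta\le\ep^c$ for some $c,C>0$. An estimate valid for all sequences of points of a set holds uniformly on that set. The letter $\theta$ always denotes an arbitrarily small positive number, on which constants may depend.

Let $f$ be smooth on a closed ball in $\mathbb R^d$. Comparing $f$ with its Taylor polynomials gives, for $0<p\le\infty$, $l<l_1$ and $0<r\le1$,
\begin{equation}\label{interp}
\|f\|_{\mathcal C^l}\lesssim r^{-l-d/p}\|f\|_{L^p}+r^{l_1-l}\|f\|_{\mathcal C^{l_1}}.
\end{equation}
Suppose that all derivatives of $f$ are $\preceq\ep^{-C}$, with $C$ independent of their order, and that $|f|\preceq A$, where $A\ge\ep^C$. By \eqref{interp}, all derivatives of $f$ are then $\preceq A$. This remains true on balls of radius $\approx1$, and we refer to it as \emph{interpolation}.

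\subsection{Analytic discs near the boundary}
In the rest of this section $N=2$.

\begin{lem}\label{disc}
Let $\varphi$ be a holomorphic map from the unit ball of $\C^k$ to $\O$, and let $\delta_0=\delta(\varphi(0))$. On compact sets, $\delta\circ\varphi$ and each of its derivatives are $O(\delta_0^{1-\theta})$, uniformly in $\varphi$.
\end{lem}

\begin{proof}
By (F1) and the sub-mean value inequality, $\int(\delta\circ\varphi)^\eta\lesssim\delta_0^\eta$. The Cauchy estimates bound all derivatives of $\delta\circ\varphi$ on compact sets. Apply \eqref{interp} with $p=\eta$.
\end{proof}

Moving the centre, we see that $\delta\circ\varphi\approx\delta_0$ on compact sets if $\varphi(0)$ is of finite order. The estimates of the gradient and the Laplacian of $\delta\circ\varphi$ give
\begin{equation}\label{lower}
|X|\lesssim\k(X),\qquad|X^\n|\lesssim\delta^{1-\theta}\k(X),\qquad L|X|^2\lesssim\delta^{1-\theta}\k(X)^2.
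\end{equation}
Affine discs give
\begin{equation}\label{upper}
\k(X)\lesssim|X^\n|/\delta+|X|/\delta^{1/2}.
\end{equation}

\begin{lem}\label{gauge}
Let $\varphi$ be as in Lemma~\ref{disc}, with $\delta_0$ small. On a ball about $0$ of fixed radius there are a real function $\psi$ and a holomorphic vector $\nu$, bounded in every $\mathcal C^l$, such that $\psi(0)=0$, $\nu(0)=\n(\varphi(0))$ and
$$d\psi+\varphi^*\alpha=O(\delta_0^{1/3}),\qquad e^{-\psi}\langle\nu,\n\circ\varphi\rangle=1+O(\delta_0^{1/3})$$
in every $\mathcal C^l$. If $k=1$, then also $\Delta(e^{-\psi}\delta\circ\varphi)\le C\delta_0^{5/4}$.

If $\varphi:\HH\to\partial\O$ is holomorphic, there are a real $\psi$ and a holomorphic $\nu$ on $\HH$ with $d\psi=-\varphi^*\alpha$ and $\langle\nu,\n\circ\varphi\rangle=e^\psi$.
\end{lem}

\begin{proof}
Let $\n_0=\n(\varphi(0))$. On a ball of fixed radius the function $v=\langle\n_0,\n\circ\varphi\rangle$ is close to $1$; let $\vartheta=\arg v$. If $X$ is a partial derivative of $\varphi$, then $H(\e,X)=O(\delta_0^{1/2-\theta})$ by \eqref{lower}. The corresponding $\bar\partial$-derivative of $v$ is $2H(\n_0,X)$. Hence
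\begin{equation}\label{logv}
\bar\partial\log v=-\varphi^*\beta+O(\delta_0^{1/2-\theta}).
\end{equation}
Restrict $\varphi$ to a complex line with coordinate $\zeta$, and consider
$$S(\zeta,s)=\delta(\varphi(\zeta)+s\n_0)/|v|=\re(se^{i\vartheta})+O(\delta_0^{1-\theta}+|s|^2).$$
At the zeros of $S$, pseudoconvexity gives
\begin{equation}\label{levi}
S_{\zeta\bar\zeta}|S_s|^2-2\re(S_{\zeta\bar s}S_s\ov{S_\zeta})+S_{s\bar s}|S_\zeta|^2\le0.
\end{equation}
Take the zeros with $\im(se^{i\vartheta})=\sigma=\pm\delta_0^{1/2}$. There $S_\zeta=-\sigma\vartheta_\zeta$ and $S_{\zeta\bar\zeta}=-\sigma\vartheta_{\zeta\bar\zeta}$ up to $O(\delta_0^{1-\theta})$. Moreover, $S_s=e^{i\vartheta}/2$ and $S_{\zeta\bar s}=-i\vartheta_\zeta e^{-i\vartheta}/2$ up to $O(|\sigma|)$. The main part of $S_{\zeta\bar s}S_s\ov{S_\zeta}$ is purely imaginary, so \eqref{levi} yields $-\sigma\vartheta_{\zeta\bar\zeta}\le C\delta_0^{1-\theta}$ for both signs of $\sigma$. Thus $\partial\bar\partial\vartheta=O(\delta_0^{1/2-\theta})$.

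By \eqref{interp}, this estimate and \eqref{logv} hold in every $\mathcal C^l$. On a smaller ball there is therefore a holomorphic $f$ with $f(0)=0$ and $\im f=\vartheta+O(\delta_0^{1/3})$ in every $\mathcal C^l$. Take $\nu=e^{-f}\n_0$ and $\psi=\log|v|-\re f$. For the estimate of the Laplacian, apply \eqref{levi} to
$$e^{-\psi}\delta(\varphi+s\nu)=e^{-\psi}\delta\circ\varphi+\re s+O(\delta_0^{1/3}|s|+|s|^2)$$
at its zero with real $s$, where $s=O(\delta_0^{1-\theta})$.

If $\varphi$ takes values in $\partial\O$, apply the first part to small inward translates of $\varphi$. In the limit $\varphi^*\alpha$ is closed, which gives $\psi$. Since $H(\e,\dot\varphi)=0$, the nonvanishing covector $e^{-\psi}\ov{\n\circ\varphi}$ is holomorphic. Thus $\nu$ exists by the B\'ezout identity in $\mathcal O(\HH)$.
\end{proof}

\subsection{The tangential radius}
Let $E_1,E_2$ be the real vector fields $\e$ and $i\e$, and let $E^I$ denote a word of length $|I|$ in them. We call $z$ \emph{$(r,\delta_0)$-flat} if $|E^IL(z)|\,r^{2+|I|}\preceq\delta_0$ for every $I$. Here $r\preceq1$ and $\delta_0\ge\ep^C$. We call a point of finite order \emph{nondegenerate} if $L\tau^2\approx\delta$.

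\begin{lem}\label{radius}
Let $z,w$ be of finite order and $\delta=\delta(z)$.
\begin{enumerate}
\item[(a)] Let $z$ be $(r,\delta_0)$-flat, with $r\ll1$. If $w$ is joined to $z$ by a path of length $\preceq r$, along which the modulus of the normal velocity has integral $\preceq\delta_0$, then $w$ is $(r,\delta_0)$-flat.
\item[(b)] The point $z$ is $(r,\delta)$-flat if and only if $r\preceq\tau(z)$.
\item[(c)] If $\varphi\in\mathcal O(\D,\O)$ and $\varphi(0)=z$, then $|\dot\varphi|\preceq\tau(z)\approx\tau\circ\varphi$ on compact sets.
\item[(d)] We have $\delta^{1/2}\lesssim\tau\lesssim1$ and $\k(X)\approx|X^\n|/\delta+|X^\e|/\tau$.
\item[(e)] If $|w-z|\preceq\delta(w)$, then $\tau(z)\preceq\tau(w)\preceq(\delta(w)/\delta)^{1/2}\tau(z)$.
\item[(f)] If $L(z)\ge\delta$, there is $\varphi\in\mathcal O(\D,\O)$ such that $\varphi(0)=z$ and $\varphi(\frac12\D)$ contains a nondegenerate point.
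\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $f$ be smooth. Applying the fundamental theorem of calculus $k$ times along the path gives
$$|f(w)|\preceq\sum_{|J|<k}r^{|J|}|E^Jf(z)|+r^k+\delta_0.$$
Take $f=E^IL$ and $k$ large.

(b) We first prove the following assertion.
\begin{itemize}
\item[$(*)$] If $\varphi\in\mathcal O(\D,\O)$, $\varphi(0)=z$ and $|\varphi-z|$ reaches $r$ on a fixed compact set, then $z$ is $(r,\delta)$-flat.
\end{itemize}
We may assume $\delta^{1/2}\le r\ll1$, since smaller $r$ are trivial and $r\approx1$ follows by using $r\ep^\theta$. After restricting and rescaling $\varphi$, the maximum of $|\varphi-z|$ on a fixed closed disc equals $r$. By interpolation, all derivatives of $\varphi$ are $\preceq r$ there. Hence $|\dot\varphi|\approx r$ on some subdisc of radius $\approx1$. On this subdisc $L\circ\varphi\preceq\delta/r^2$ and $|\dot\varphi^\n|\preceq\delta$ by \eqref{lower}. The chain rule and interpolation show there that, for smooth $f$ and $A\succeq\delta$,
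\begin{equation}\label{jets}
|f\circ\varphi|\preceq A\quad\Longrightarrow\quad|(E_if)\circ\varphi|\preceq A/r.
\end{equation}
So the points of the subdisc are $(r,\delta)$-flat, and (a) gives $(*)$. In particular, $z$ is $(\tau(z),\delta)$-flat.

Conversely, let $z$ be $(r,\delta)$-flat, let $r_1=r\ep^\theta$, and choose $l$ with $r_1^l\ll\delta$. There is a curve $g(t)=z+t\e(z)+\sum_{k=2}^la_kt^k\n(z)$ with bounded coefficients such that $f=\delta\circ g-\delta$ satisfies $\partial_t^kf(0)=0$ for $1\le k\le l$. The normal component of $\dot g$ is $2f_t$. Therefore $f_{t\bar t}=H(\dot g,\dot g)$ is a linear combination, with smooth coefficients, of $L\circ g$, $\delta+f$, $f_t$ and $f_{\bar t}$. Likewise, the first derivatives of $(E^IL)\circ g$ are such combinations of $(E_iE^IL)\circ g$, $f_t$ and $f_{\bar t}$. Differentiating, we find that $A=\sum_{k\le l}|\nabla^kf(0)|r_1^k$ satisfies
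$$A\lesssim\sum_{|I|\le l}|E^IL(z)|r_1^{2+|I|}+\delta r_1^2+r_1A.$$
Thus $A\ll\delta$, and $\delta\circ g\ge\delta/2$ for $|t|\le r_1$. Hence $\tau(z)\ge r_1$.

(c) The bound for $\dot\varphi$ follows from $(*)$ and (b). Suppose that $\tau(w)\gg\tau(z)$ for a point $w$ of the disc, and choose $\tau(z)\ll r\ll\tau(w)$. By (a), $z$ is $(r,\delta)$-flat, contrary to (b). The roles of $z$ and $w$ are symmetric.

(d) The bounds for $\tau$ follow from \eqref{lower} and \eqref{upper}. The lower bound for $\k$ follows from \eqref{lower} and (c). For the upper bound, add a linear normal term to a reparametrization of the disc $g$ above.

(e) This follows from (b), because $|E^IL(z)-E^IL(w)|\preceq\delta(w)$.

(f) If $\tau=\tau(z)\approx1$, the point $z$ itself will do. Otherwise take a disc through $z$ on which $|\dot\varphi|\approx\tau$. Suppose that $L\circ\varphi\le A$, where $\delta\le A\ll\delta/\tau^2$. By \eqref{jets}, $|E^IL(z)|\preceq A\tau^{-|I|}$. Since $\tau\ll1$, only finitely many words matter for $(\tau\ep^{-\theta},\delta)$-flatness. So $z$ has this property for small $\theta$, contrary to (b).
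\end{proof}

\subsection{Extremal points}

\begin{lem}\label{record}
Let $v\le C\log(1/\delta)+C$ be plurisubharmonic on $\O$, let $s>0$, and suppose that $v_s=v+s\log\delta$ is not bounded above. Then there are points $z$ tending to $\partial\O$ such that $v_s(z)\to\infty$, $L(z)\ge\delta(z)$, and $v_s\le v_s(z)+O(1)$ on $\{\delta\ge\delta(z)\}$.
\end{lem}

\begin{proof}
Fix $K>C$. For $a>0$, the function $v_s-K\log(1+a/\delta)+T|z|^2$ attains its maximum at some $z\in\O$, and the maximum tends to infinity as $a\to0$. Testing the Levi form at $z$ in the direction $\e$ gives $-(s+K)H(\e,\e)\ge T\delta$. Hence $L\ge\delta$ if $T$ is large. The other assertions follow from maximality.
\end{proof}

\section{Proof of Theorem \ref{cont}}\label{smooth}

We show that continuity of $G$ on $\ov{\O'}$ implies smoothness of $F$ on $\ov\O$. The theorem follows by applying this statement to $G$ and then to $F$.

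Fix $m\ge1$, and take $t_0$ from (F2). Let $P_p$ be the Bergman projection with weight $e^{-t_0|z-p|^2}$. It is conjugate to $P_0$ by multiplication with $e^{t_0\langle z,p\rangle}$. So it is bounded on $L^2$ and on $W^m$, uniformly for $p$ in bounded sets. For large $\lambda$ put
$$w=\min(\delta,1/\lambda),\qquad\|g\|_\lambda=\sum_{k\le m}\|w^m\nabla^kg\|_{L^2}.$$

We claim that $\|P_pg\|_\lambda\lesssim\|g\|_\lambda$, uniformly in $\lambda$. Let $g_1$ be a Sobolev extension of the restriction of $g$ to $\{\delta>1/\lambda\}$, so that $\|g_1\|_{W^m}\lesssim\lambda^m\|g\|_\lambda$. The function $g_0=g-g_1$ vanishes on that set. Hardy's inequality along the normals gives $\|g_0\|_{L^2}\lesssim\|g_0\|_\lambda\lesssim\|g\|_\lambda$. The Cauchy estimates give $\|P_pg_0\|_\lambda\lesssim\|P_pg_0\|_{L^2}$, while $\|P_pg_1\|_\lambda\lesssim\lambda^{-m}\|P_pg_1\|_{W^m}$. This proves the claim.

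Let $f=u\cdot h\circ F$ with $h$ entire, and take $\Phi$ from (F3). Then $P_p(e^{t_0|z-p|^2}(f-\Phi))=0$, and so
$$f=P_p\big(e^{t_0|z-p|^2}\Phi\big)+P_p\big((1-e^{t_0|z-p|^2})f\big).$$
Since $w$ is a nondecreasing function of $\delta$, Hardy's inequality also gives, for small $r$ and $k<m$,
$$\|w^m\nabla^kf\|_{L^2}\le Cr\|w^m\nabla^{k+1}f\|_{L^2}+C_r\lambda^{-m}\|f\|_{L^2}.$$
The claim and the Leibniz rule therefore yield
\begin{equation}\label{spread}
\int_\O w^{2m}|\nabla^mf|^2\le C\lambda^{-2m}\|h\|^2_{\mathcal C^k(\ov{\O'})}+C\int_\O|z-p|^2w^{2m}|\nabla^mf|^2,
\end{equation}
with $k$ as in (F3) and $C$ independent of $h$, $p$ and $\lambda$.

Extend $G$ to a bounded, uniformly continuous map on $\C^N$. For $q\in\C^N$, apply \eqref{spread} to $f_q=ue^{t\langle F,q\rangle}$ and $p=G(q)$, and integrate against $e^{-t|q|^2}dq$. The integrals are finite by the Cauchy estimates. For fixed $z$,
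$$|\nabla^mf_q(z)|^2e^{-t|q|^2}=e^{t|F(z)|^2}\,|\Pi_z(\bar q)|^2e^{-t|q-F(z)|^2},$$
where $\Pi_z$ is a vector-valued polynomial of degree at most $m$. By scaling and the equivalence of norms on such polynomials, the proportion of the $q$-integral coming from $|q-F(z)|>r$ tends to zero as $tr^2\to\infty$, uniformly in $z$. For $|q-F(z)|\le r$, the distance $|z-G(q)|$ is uniformly small when $r$ is small.

Choosing $r$ small and then $t$ large, we can thus absorb the last term in the integrated form of \eqref{spread}. Multiply by $\lambda^{2m}$ and let $\lambda\to\infty$. Monotone convergence gives
$$\int\|\nabla^mf_q\|_{L^2}^2\,e^{-t|q|^2}dq<\infty.$$
The monomials in $\bar q$ are orthogonal, so $uF^J\in W^m$ for every multi-index $J$. As $m$ is arbitrary, $uF^J\in\mathcal C^\infty(\ov\O)$. By (F1) and the Cauchy estimates for $G$ we have $|u|\gtrsim\delta^{N/\eta}$. Hence $F$ is smooth by (F4).\qed

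\section{Reflection at nondegenerate points}\label{refl}

From now on $N=2$. Fix a nondegenerate point $z_0$, and put $\ep=\delta(z_0)$ and $\tau_0=\tau(z_0)$. Let $\lambda=\ep^{-\mu}$ and $\Lambda=\ep\lambda$. In this section $c$ and $C$ are independent of $\mu$. We take $\mu>0$ so small that each of the finitely many quantities $\ep^c\lambda^C$ below is at most $\lambda^{-10}$.

\subsection{A chart}
Take an almost extremal disc for $\e$ at $z_0$, restrict it to a disc of radius $\approx1$, and rescale. By Lemmas~\ref{disc}--\ref{radius} and interpolation, we obtain $g:2\D\to\O$, together with $\psi$ and $\nu$, such that
$$g(0)=z_0,\qquad|\dot g|\approx\tau_0,\qquad L\circ g\approx\ep/\tau_0^2,$$
and such that $\ell=\ep-e^{-\psi}\delta\circ g$ satisfies $|\ell|\le\ep/10$. For $|t|<2$ and $|\zeta|<100\Lambda$ put
$$\chi(t,\zeta)=g(t)+(\zeta-\ep)\nu(t),\qquad\rho=e^{-\psi}\delta\circ\chi=\re\zeta-\ell(t)+\mathcal E.$$
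We pull everything back by $\chi$ without changing the notation. All derivatives of $\rho$ are bounded. The $t$-derivatives of $\ell$, of every order, are $\preceq\ep$. Those of $\mathcal E$ are $O(\ep^{1/3}\Lambda)$, and those of $\mathcal E_\zeta$ are $O(\ep^{1/3})$.

Since $\sqrt L$ is Lipschitz, $L\approx\ep/\tau_0^2$ throughout the chart. So its boundary points are strongly pseudoconvex, and computing the Levi form from $\rho$ gives
\begin{equation}\label{ell}
\ell_{t\bar t}\approx\ep.
\end{equation}
For $X=X^t\partial_t+X^\zeta\partial_\zeta$ we have $|X|\approx\tau_0|X^t|+|X^\zeta|$. Also $|\psi_t|\preceq\tau_0+\ep^{1/3}$. Thus \eqref{lower} gives, wherever $\rho>0$,
\begin{equation}\label{comp}
|X^\zeta|\preceq\k(X),\qquad|X^t|\preceq\rho^{-\theta}(\rho/\ep)^{1/2}\k(X),\qquad|\partial\rho(X)|\preceq\rho^{1-\theta}\k(X).
\end{equation}
On the convex set $\cR=\{|t|\le1,\ \re\zeta\ge\ep,\ |\zeta|\le\Lambda\}$ we have $\rho\sim\re\zeta$, and Lemma~\ref{radius} gives
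\begin{equation}\label{norm}
\tau_0\preceq\tau\preceq(\rho/\ep)^{1/2}\tau_0,\qquad\k(X)\approx|X^\zeta|/\rho+|X^t|\tau_0/\tau.
\end{equation}

\subsection{The normal field of the target}
Define $\psi'$ on $\cR$ by integrating $-F^*\alpha'$ along segments issuing from $(0,\Lambda)$. By Lemma~\ref{gauge} and (F1), in the coordinates $(t,\zeta/\Lambda)$ we have $d(F^*\alpha')=O(\ep^c\lambda^C)$. Hence
\begin{equation}\label{psi}
d\psi'+F^*\alpha'=O(\ep^c\lambda^C).
\end{equation}
The function $\psi'$ and its $t$-derivatives are $O(\log\lambda)$. Put
$$Y=e^{\psi'}(DF)^{-1}\n',\qquad U=e^{-\psi'}\delta',\qquad M=\Lambda/U(0,\Lambda),\qquad U_*(d)=\min_{|\zeta-d|\le d/2}U(0,\zeta).$$
Then $\k(Y)\approx1/U$ and $U_*(d)\approx U(0,d)$. Let $\cR_0$ be the part of $\cR$ where $|t|\le1/2$ and $|\zeta|\le\ep\lambda^{1/2}$.

\begin{prop}\label{poly}
The following statements hold.
\begin{enumerate}
\item[(a)] On $\cR$ we have $M\lambda^{-2}/\ep\preceq1/U\preceq M/\rho$. On $\cR\cap\{t=0\}$, the function $\psi'$ differs by $O(1)$ from a harmonic function, and $U$ agrees, up to a factor tending to $1$, with a positive superharmonic function on $\{\rho(0,\cdot)>0,\ |\zeta|<5\Lambda\}$.
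\item[(b)] There are polynomials $p,q$ in $\zeta$ of degree at most $9$, with coefficients holomorphic in $t$, such that $|Y^\zeta-p|+\ep|Y^t-q|\le M\lambda^{-4}$ on $\cR_0$.
\item[(c)] For each $t$ there is a polynomial $P(t,\cdot)$ of degree at most $9$, real on $i\mathbb R$, such that
$$|P(t,\zeta-\ell)-(p-2\ell_tq)|\le M\lambda^{-4}\quad\text{on }\cR_0.$$
If $|y|\le d$ and $10\ep\le d\le\ep\lambda^{1/2}$, then
$$-M\lambda^{-4}\le P(0,iy)\le Cd/U_*(d)+M\lambda^{-4}.$$
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. A slice.} Fix $t$. On the slice $\{\rho(t,\cdot)>0\}$ there is a conformal coordinate
$$\omega=x+iy=\zeta-\ell+O(\ep^{1/3}\Lambda),\qquad x\sim\rho,$$
which is smooth up to the boundary and covers the half-disc $\{x>0,\ |\omega|<10\Lambda\}$. Indeed, take for $x$ the harmonic function with the boundary values of $\rho$ on a smooth subdomain of size $\sim\Lambda$. Since $\Delta_\zeta\rho=O(1)$, we have $\nabla(x-\rho)=O(\Lambda)$.

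By (F5), $F$ is smooth up to the diameter. By Lemma~\ref{gauge} and (F1), the form $d(F^*\alpha')$ is $O(x^{c-2})$ on the half-disc. Its Green potential for $\HH$ is $O(x^c)$, with gradient $O(x^{c-1})$. Correcting $F^*\alpha'$ by the conjugate differential of this potential, we obtain a real function $\psi'$, continuous up to the diameter, with
$$d\psi'+F^*\alpha'=O(x^{c-1}),\qquad\Delta\psi'=-\operatorname{div}F^*\alpha'.$$
After adding a constant, it agrees on $\cR$ with the function in \eqref{psi} up to $O(\ep^c\lambda^C)$. In Steps 1--3 we use this new $\psi'$ to define $Y$ and $U$.

The coefficient of $F^*\beta'$ is linear in $\ov{F_\omega}$. Hence $|\Delta\psi'|\lesssim|F_\omega|^2\sim\Delta|F|^2$, and $\psi'$ is harmonic up to a bounded function. On discs of radius $\sim x$, the gradient and the Laplacian of $\psi'$ agree with those of the function from Lemma~\ref{gauge} up to $O(x^{c-1})$ and $O(x^{c-2})$. So Lemmas~\ref{disc} and~\ref{gauge} give, with a smaller $c$,
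\begin{equation}\label{super}
\Delta U\le x^{c-2}U.
\end{equation}

\emph{Step 2. Consequences of \eqref{super}.} Let $a=\ep^{c/4}$ and $V=U^{1-a}x^{a/2}$. By the Cauchy--Schwarz inequality,
$$\Delta V\le V\big(x^{c-2}-a^2/(4x^2)\big)\le0.$$
Also $V/U\to1$ on $\cR$. Comparing $V$ with a Green function of the half-disc gives $U\preceq(\Lambda/x)U(0,\Lambda)$ on $\cR$. This is the lower bound for $1/U$ in (a).

On the rectangle $0<x<d/3$, $|y-y_0|<d$, consider
$$v=x+x^{1+c/2}+\big(x^2-(y-y_0)^2\big)/d.$$
It satisfies $\Delta v\ge x^{c-2}v$. It is at most $d$ on the side $x=d/3$ and nonpositive on the other sides. The maximum principle for $\Delta-x^{c-2}$ gives
\begin{equation}\label{hopf}
U(x+iy_0)\ge\frac xd\min_{|y-y_0|\le d}U(d/3+iy),\qquad0<x<d/3.
\end{equation}
Taking $d\sim\Lambda$ and using Lemma~\ref{disc}, we get $U\succeq x/M$ for $|\omega|\le3\Lambda$. This proves (a).

\emph{Step 3. Reflection.} On the diameter, $F^*\partial\delta'=a_F\,\partial\delta$, where $a_F>0$ by \eqref{hopf}. The Levi forms correspond up to the factor $a_F$, so $DF$ is invertible there. Thus $Y$ is continuous up to the diameter, and on it $2\partial\rho(Y)=\lim\rho/U>0$.

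Define a $(1,0)$-covector and a function by
$$\xi=2\partial\rho-2\rho\,\frac{\partial_{\bar\zeta}(\partial\rho)}{\rho_{\bar\zeta}},\qquad B=\xi(Y).$$
Then $\xi=2\partial\rho$ on the diameter and $\partial_{\bar\zeta}\xi=O(\rho)$. Since $\rho_{t\bar\zeta}=O(\ep^{1/3})$, the estimates \eqref{comp} give $|\xi(X)|\preceq x^{1-\theta}\k(X)$. They also give $B-2\partial\rho(Y)=O(M\ep^c\lambda^C)$ on $\cR$.

The vector $\partial_{\bar\omega}(e^{\psi'}\n')$ has normal component $O(e^{\psi'}x^{c-1})$ and length $O(e^{\psi'}/x)$. By \eqref{upper} and (F1),
$$\k(\partial_{\bar\omega}Y)\lesssim x^{c-1}/U\preceq Mx^{c-2}.$$
The term $(\partial_{\bar\omega}\xi)(Y)$ is $\preceq M/\tau_0\preceq M\ep^{-1/2}$. Hence, with a smaller $c$,
$$|B|\preceq Mx^{-\theta},\qquad|\partial_{\bar\omega}B|\preceq Mx^{c-1}.$$
Extend $B$ continuously to $|\omega|<3\Lambda$ by $B(-\bar\omega)=\ov{B(\omega)}$. The Cauchy transform of $\partial_{\bar\omega}B$ has the same symmetry and is $\preceq M\Lambda^c$. Subtracting it leaves a holomorphic function that is real on $i\mathbb R$ and $\preceq M$ on $|\omega|<2\Lambda$. Let $P(t,\cdot)$ be its Taylor polynomial of degree $9$. Then
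$$|B-P(t,\omega)|\preceq M\lambda^{-5}\quad\text{for }|\omega|\le2\ep\lambda^{1/2}.$$
The bounds for $P(0,iy)$ follow from the positivity of $B$ on the diameter, from \eqref{hopf}, and from the superharmonicity of $V$. Returning to the original $\psi'$, we have shown that
\begin{equation}\label{Yrho}
|2\partial\rho(Y)-P(t,\zeta-\ell)|\preceq M\lambda^{-5}\qquad\text{on }\cR\cap\{|\zeta|\le\ep\lambda^{1/2}\}.
\end{equation}

\emph{Step 4. The tangential component.} On $\cR$ we have $|Y^\zeta|+\ep|Y^t|\preceq M$. By \eqref{psi} and \eqref{upper}, $\k(\partial_{\bar t}Y)\preceq\ep^c\lambda^C/U$. Consequently, up to errors $O(M\lambda^{-9})$,
\begin{equation}\label{two}
\partial_{\bar t}Y^\zeta=\ep\,\partial_{\bar t}Y^t=0,\qquad2\partial\rho(Y)=Y^\zeta-2\ell_tY^t,\qquad\partial_{\bar t}\big(\partial\rho(Y)\big)=-\ell_{t\bar t}Y^t.
\end{equation}
For a function $f(t,\zeta)$, let $\mathcal Df$ be its difference from the Lagrange interpolant in $\zeta$ at ten equally spaced points of $[\ep\lambda^{1/2}/2,\ep\lambda^{1/2}]$. By \eqref{Yrho}, $|\mathcal D(\partial\rho(Y))|\preceq M\lambda^{-5}$. The Cauchy estimates bound all $t$-derivatives of $Y$ by one fixed power of $1/\ep$. So interpolation gives the same bound for $\partial_{\bar t}\mathcal D(\partial\rho(Y))$.

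Now \eqref{two} and \eqref{ell} yield $\ep|\mathcal DY^t|\preceq M\lambda^{-5}$, and then $|\mathcal DY^\zeta|\preceq M\lambda^{-5}$. By \eqref{two}, the interpolants of $Y^\zeta$ and $Y^t$ become holomorphic in $t$ after subtracting Cauchy transforms of admissible size. This gives $p$ and $q$, and proves (b) and (c).
\end{proof}

We record three consequences. By (a) and comparison with Green functions,
\begin{equation}\label{harnack}
(d_1/d_2)\,U_*(d_1)\lesssim U_*(d_2)\lesssim(d_2/d_1)\,U_*(d_1),\qquad2\ep\le d_1\le d_2\le\Lambda/2.
\end{equation}
The errors in (b) have Kobayashi--Royden length $\ll1/U$, so
\begin{equation}\label{U}
1/U\approx|p|/\rho+|q|\tau_0/\tau\quad\text{on }\cR_0.
\end{equation}
Finally, discard the coefficients of $p(0,\cdot)$ and $q(0,\cdot)$ that are smaller than every power of $\ep$. There are then $\gamma_0\in(0,\mu/2)$ and integers $k,l\ge0$ such that
\begin{equation}\label{mono}
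p(0,\zeta)=p_k\zeta^k(1+o(1)),\qquad q(0,\zeta)=q_l\zeta^l(1+o(1))\qquad\text{for }\ep\ll|\zeta|\le\ep^{1-\gamma_0}.
\end{equation}
In this range $|q(0,\zeta)|\succeq|q(0,\ep)|$.

\section{The motion of a normal line}\label{motion}

We keep the notation of Section~\ref{refl}, and put $h(\zeta)=F(\chi(0,\zeta))$ and $x=\re\zeta$. Note that $x|\dot h|\lesssim1$.

\begin{prop}\label{slow}
There is $\gamma>0$ such that $\int_\ep^{\ep^{1-\gamma}}|\dot h(x)|\,dx=o(\log(1/\ep))$.
\end{prop}

\begin{proof}
Suppose not. Call $d$ \emph{active} if $\ep\ll d\ll\ep^{1-\gamma_0}$ and $d|\dot h(d)|\approx1$. Then there are active $d\le\ep^{1-\gamma}$ for every $\gamma>0$.

Lemma~\ref{radius}(d) and the invariance of $\k$ give $\tau'\delta'\approx|u|\tau x$. Computing the determinant of $\dot h$ and $\n'$, we obtain on the slice $t=0$
\begin{equation}\label{det}
\tau'\approx|u|e^{-\psi'}x\tau/U,\qquad x|\dot h^\e|\approx\tau'\cdot U|Y^t|\tau_0/\tau,\qquad x|\dot h^\n|\preceq\delta'\ll1.
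\end{equation}
Both factors in the middle formula are $\preceq1$. So at an active $d$,
\begin{equation}\label{active}
\tau'\approx1,\qquad1/U\approx|q|\tau_0/\tau.
\end{equation}

\emph{Step 1. At an active $d$ we also have $1/U\approx|p|/d$.} Otherwise $|p|/d\ll|q|\tau_0/\tau$ at $d$. Consider the rectangle
$$d/\lambda_1\le x\le Kd,\qquad d\le\im\zeta\le3Kd.$$
Here $K$ is so large that the side $x=d/\lambda_1$ has harmonic measure at least $7/8$ from $d+2Kdi$. We take for $\lambda_1$ a small positive power of $1/\ep$. By \eqref{mono} and Lemma~\ref{radius}(e), the second term in \eqref{U} then dominates on the whole rectangle. Thus $\tau/U$ is constant there, in the sense of $\approx$. By \eqref{det} and Proposition~\ref{poly}(a), $\log\tau'-\log x$ is harmonic up to $o(\log(1/\ep))$.

If $\tau'\ge\lambda_1^{-3/4}$ on the whole rectangle, then the mean value formula gives $\tau'\succeq\lambda_1^{7/32-3/32}$ at $d+2Kdi$, which is impossible. So $\tau'(\zeta_2)<\lambda_1^{-3/4}$ at some point $\zeta_2$. On the side $x=Kd$ we have $\tau'\approx1$, by \eqref{active} and Lemma~\ref{radius}(c).

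Increase $x$, starting from $\zeta_2$, until reaching a point $\zeta_1$ with $\tau'(\zeta_1)\approx r:=\lambda_1^{-1/4}$, so that $\tau'\preceq r$ on $[\zeta_2,\zeta_1]$. The image of this segment under $h$ has length $\preceq r$. Hence $\psi'$ varies by $o(1)$ along it, and $\delta'/\tau$ is constant in the sense of $\approx$. By Lemma~\ref{radius}(e),
$$\delta'\preceq\delta_0:=\lambda_1^{1/2}\delta'(\zeta_2)\quad\text{on }[\zeta_2,\zeta_1].$$
So the normal velocity of the image has integral $\preceq\delta_0$. The point $h(\zeta_1)$ is $(r,\delta_0)$-flat, and by Lemma~\ref{radius}(a) so is $h(\zeta_2)$. Therefore $h(\zeta_2)$ is $(r\lambda_1^{-1/4},\delta'(\zeta_2))$-flat, and $\tau'(\zeta_2)\succeq\lambda_1^{-1/2}$. This is a contradiction.

\emph{Step 2. The form of $Y$.} By Step 1, at all active $d$ we have $\tau/\tau_0\approx|q_l/p_k|\,d^{\,l+1-k}$. On the other hand, $1\preceq\tau/\tau_0\preceq(d/\ep)^{1/2}$. Since there are active $d\le\ep^{1-\gamma}$ for every $\gamma$, it follows that $|q_l/p_k|\ep^{l+1-k}\approx1$ and that $0\le l+1-k\le1/2$. Hence $k=l+1$ and $|q_l|\approx|p_k|$, and $\tau\approx\tau_0$ at an active depth $d_0$.

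By Lemma~\ref{radius}(c),(e), for $\ep\ll d\le d_0$, $|t|\le1/2$ and $\zeta/d$ in compact subsets of $\HH$, we get
$$\tau\approx\tau_0,\qquad1/U\approx|p_k|d^{k-1}.$$
In view of \eqref{U}, this gives $|p(t,\zeta)|\preceq|p_k|d^k$ and $|q(t,\zeta)|\preceq|p_k|d^{k-1}$. These bounds hold for all such $d$, and they pass to the individual terms of the polynomials. So for $\ep\ll d\ll d_0$ only the terms of degrees $k$ and $k-1$ survive, for every $t$. Moreover, $\ep q\ll|p_k|d^k$, so $P(t,\cdot)$ has the same dominant term as $p(t,\cdot)$.

By Proposition~\ref{poly}(c), $k$ is even, and by \eqref{harnack}, $k\le2$. Thus $k=2$. The coefficient of $\zeta^2$ is holomorphic in $t$ and real up to an error $\ll|p_2|$. Up to such an error it is therefore a constant $-A$, and $A>0$ by Proposition~\ref{poly}(c). The coefficient of $\zeta$ in $q$ is $\preceq A$, and it is $\approx A$ at $t=0$. After a holomorphic change of $t$ on a disc of radius $\approx1$, we conclude that
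\begin{equation}\label{model}
Y=A(\zeta\partial_t-\zeta^2\partial_\zeta)+Z,\qquad\k(Z)\ll Ad.
\end{equation}

\emph{Step 3. Choice of a scale.} Put $m(d)=AdU_*(d)$. Then $m(d)\approx1$, and $m(d)\lesssim1$ by Proposition~\ref{poly}(c). By our assumption there are $\ep\ll d_1\ll d_2\ll d_0$ and a constant $c_0>0$ with $\int_{d_1}^{d_2}|\dot h|\ge2c_0\log(d_2/d_1)$. By \eqref{harnack}, $m$ is comparable on $[d_1,d_2]$ with $m^*(x)=\max_{[d_1,x]}m$. Let $K\to\infty$ so slowly that $K\log(m^*(d_2)/m^*(d_1))=o(\log(1/\ep))$. Let $d$ minimize
$$\int_{d_1}^x|\dot h|-c_0\log x-K\log m^*(x)$$
on $[d_1,d_2]$. Since $x|\dot h|$ is bounded, $d\ll d_2$. For every fixed $T>1$,
\begin{equation}\label{scale}
\int_d^{Td}|\dot h|\ge c_0\log T,\qquad\lim\frac{m(Td)}{m(d)}\le C,
\end{equation}
with $C$ independent of $T$.

From now on we use $\zeta/d$ as the variable and call it $\zeta$. We normalize $\psi'$ to vanish at $(0,1)$, which does not change $m(d)$. Put $\ep'=U_*(d)$, $m=m(d)$ and $m_\infty=\lim m$. The maps $h$ converge to a bounded holomorphic map $h_\infty:\HH\to\partial\O'$, which is nonconstant by \eqref{scale}. By Proposition~\ref{poly}(a), the functions $U(0,\cdot)/\ep'$ converge in $L^1_{loc}(\HH)$ to a superharmonic function $U_\infty$. By \eqref{model}, $\ep'Y$ equals $m(\zeta\partial_t-\zeta^2\partial_\zeta)$ up to an error $\ll1$. The flow of this model field preserves $\zeta e^t$ and increases $1/\zeta$ at the rate $m$.

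\emph{Step 4. A family of fixed size.} Consider the disc
$$g_1(b)=G\big(h(1)+\ep'b\,\n'(h(1))\big),\qquad|b|<1/2.$$
Lemma~\ref{gauge} provides $\psi_1$ and $\nu_1$ for it on a fixed disc $|b|<r$. Put
$$\Pi(b,a)=g_1(b)+da\,\nu_1(b).$$
This map takes values in $\O$ on compact subsets of $r\D\times\HH$, for almost all indices.

Let $a_1\in\HH$ and $\zeta_1=1+a_1$, with $\dot h_\infty(\zeta_1)\ne0$. Apply Lemma~\ref{gauge} to $h$ near $\zeta_1$. Scale the resulting vector $\nu'$ so that $e^{-\psi'}\langle\nu',\n'\rangle-1\ll1$. The map $(s,v)\mapsto h(s)+v\nu'(s)$ is a coordinate system on a fixed neighbourhood of $h_\infty(\zeta_1)$. So near $(0,a_1)$ we can write
$$F\circ\Pi=h(s)+\ep'w\,\nu'(s)$$
with holomorphic functions $s(b,a)$ and $w(b,a)$. We claim that they converge, and that
\begin{equation}\label{limit}
s\to1+a+m_\infty ab,\qquad w\to b/(1+a+m_\infty ab).
\end{equation}

First let $|b|\le\ep^\theta$. A segment of length $O(\ep')$ in the direction $\n'$ pulls back, by \eqref{psi}, to an integral curve of $\ep'Y$ up to an error $\ll1$. So $g_1(b)$ has coordinates $t=\log(1+mb)$ and $\zeta=1/(1+mb)$, up to such an error. Adding $da\,\nu_1$ adds $a$ to $\zeta$, again up to an error $\ll1$, because $\psi$ and $\psi_1$ are both approximate primitives of $-\alpha$. The resulting point is reached by the model flow from $(0,1+a+mab)$ in time $b/(1+a+mab)$.

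Next, \eqref{lower} shows that $|ds|\lesssim\k'$ and $|dw|\le(\ep^{-o(1)}+C|w|)\k'$. Hence $s$ and $w$ agree with the formulas in \eqref{limit}, with $m$ in place of $m_\infty$, up to $O(\ep^c)$ for $|b|\le\ep^\theta$. Here $c$ does not depend on $\theta$. By the Cauchy estimates, all Taylor coefficients at $(0,a_1)$ have the limits stated.

It remains to see that $w$ is bounded on a fixed neighbourhood. Gronwall's inequality gives $|w|\preceq1$. Therefore $F\circ\Pi\in\O'$ implies
\begin{equation}\label{pos}
U(0,s)/\ep'+\re w\ge-o(1).
\end{equation}
The maps $(b,a)\mapsto(b,s)$ converge to a local biholomorphism, so the first term of \eqref{pos} is bounded in $L^1$. Thus the negative part of the pluriharmonic function $\re w$ is bounded in $L^1$. Since $w(0,a_1)\to0$, the function $w$ is locally bounded. This proves \eqref{limit}.

\emph{Step 5. The case $m_\infty=0$.} By the identity theorem, $F\circ\Pi\to h_\infty(1+a)$ on all of $r\D\times\HH$. So for $a$ near $a_1$, the coordinates above apply for all $|b|<r$, and so do \eqref{limit} and \eqref{pos}. Since $a_1$ is almost arbitrary, we obtain $U_\infty(\zeta)\ge r/|\zeta|$ for $\re\zeta>1$. The Poisson integral over the line $\re\zeta=2$ now gives $U_\infty\gtrsim T^{-1}\log T$ on $|\zeta-T|\le T/2$, for large $T$. Hence $\lim m(Td)/m(d)\gtrsim\log T$, contrary to \eqref{scale}.

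\emph{Step 6. The case $m_\infty>0$.} Take $a_1>0$. Near $(0,a_1)$ we use the following coordinates for the parameters of $\Pi$:
$$s=1+a+m_\infty ab,\qquad\zeta=a+1/(1+m_\infty b).$$
By \eqref{limit}, $1/\zeta=1/s+m_\infty w$ in the limit. Translation in $a$ adds to $\zeta$ and preserves $s/\zeta$. Translation in $w$ adds to $1/\zeta$ and preserves $s$. We shall compose these two translations many times.

Write $z_1\equiv z_2$ for two sequences of points if they are joined by a bounded number of analytic discs, the parameters of the consecutive points tending to $0$. This relation is preserved by $F$ and $G$, and equivalent points have the same limit. It is also preserved by inward translations, in the following sense. Let $z_1\equiv z_2$ tend to the boundary, and let $v\to0^+$. Let $X_1,X_2$ be bounded vectors whose normal components have the same limit in $\HH$. Then
$$z_1+vX_1\equiv z_2+vX_2.$$
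Indeed, after shrinking the discs slowly, their translates by $vX_1$ lie in the domain. The remaining displacement $v(X_2-X_1)$ takes place at depth $\gtrsim v$ and has normal component $o(v)$, so it lies on a long affine disc.

We define maps $\Phi_j$ of $\sigma\in\HH$ inductively. Put $\Phi_0=\Pi(0,a_1)$ and
$$\Psi_j=\Phi_{j-1}+d\zeta_1\sigma\,\nu_{j}^*(\sigma),\qquad\Phi_j=G\Big(F\circ\Psi_j+\frac{\ep'\sigma}{m_\infty\zeta_1(1+\sigma)}\,\nu_j^{**}(\sigma)\Big).$$
Here $\nu_j^*$ and $\nu_j^{**}$ are given by the last part of Lemma~\ref{gauge} for the limit maps $\lim\Phi_{j-1}$ and $\lim F\circ\Psi_j$. Both $\sigma$ and $\sigma/(1+\sigma)$ lie in $\HH$, so both translations point inward. Thus $\Phi_j$ is defined and holomorphic on each compact subset of $\HH$, for almost all indices, and it tends to the boundary.

We claim that, for small $\sigma\in\HH$, the point $\Phi_j(\sigma)$ is equivalent to the value of $\Pi$ at
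$$(s,\zeta)=\big(\zeta_1(1+\sigma)^j,\ \zeta_1\big).$$
Assume this for $j-1$. Near $0$, the map $\lim\Phi_{j-1}$ factors through $\lim g_1$. So we may normalize $\nu_j^*$ to have the same normal component there as $\lim\nu_1$. The first translation is then equivalent to adding $\zeta_1\sigma$ to $a$, which multiplies $s$ and $\zeta$ by $1+\sigma$. Similarly, $\lim F\circ\Psi_j$ factors through $h_\infty$ near $0$, and we normalize $\nu_j^{**}$ to have the same normal component as $\lim\nu'$. The second translation is then equivalent to a translation in $w$ that brings $\zeta$ back to $\zeta_1$. This proves the claim.

Consequently,
$$\lim F(\Phi_j(\sigma))=h_\infty\big(\zeta_1(1+\sigma)^j\big)$$
for small $\sigma\in\HH$, and hence for all $\sigma>0$. The left side is holomorphic on $\HH$ and bounded independently of $j$. The Cauchy estimate for $1\le\sigma\le3$ gives $x|\dot h_\infty(x)|\lesssim1/j$ on $[2^j\zeta_1,4^j\zeta_1]$. So $\int_1^T|\dot h_\infty|=o(\log T)$, contrary to \eqref{scale}.
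\end{proof}

\section{Proofs of Proposition \ref{holder} and Theorem \ref{main}}\label{end}

By Proposition~\ref{slow} and \eqref{psi}, for every nondegenerate point there is $d$ with $\ep\ll d\le\ep^{1-\gamma_0}$ such that
\begin{equation}\label{notwist}
e^{\psi'(0,d)}\approx e^{\psi'(0,\ep)}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{holder}]
We first show that $\delta'\gtrsim\delta^s$ for every $s>1$. Suppose that this fails for some $s$. The function $v=-\log\operatorname{dist}(F,\partial\O')$ is plurisubharmonic, and by (F1) Lemma~\ref{record} applies to it. By Lemmas~\ref{radius}(f) and~\ref{disc}, there is a nondegenerate point $z_0$ at which $\delta$ and $\delta'$ have the same orders as at the extremal point. In the chart of $z_0$, extremality gives
$$\delta'(0,d)\succeq(d/\ep)^s\,\delta'(0,\ep).$$
But \eqref{harnack} and \eqref{notwist} give $\delta'(0,d)\preceq(d/\ep)\,\delta'(0,\ep)$, a contradiction. Exchanging $F$ and $G$, we conclude that $\log\delta'/\log\delta\to1$ at the boundary.

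Next we show that $\|(DF)^{-1}\|\lesssim\delta^{-s}$ for some $s<1$. Otherwise apply Lemma~\ref{record} to $v=\log\|(DF)^{-1}\|$, with exponents $s$ increasing to $1$. We get a sequence $z_0$ with $\ep=\delta(z_0)\to0$, $L(z_0)\ge\ep$ and $\|(DF)^{-1}(z_0)\|\succeq1/\ep$. Since $\delta'\approx\ep$, the estimates \eqref{lower} and \eqref{upper} show that $(DF)^{-1}\e'$ has length $\preceq\ep^{-1/2}$. They also show that $(DF)^{-1}\n'$ has normal component $\preceq1$. So the tangential component of $(DF)^{-1}\n'$ is $\succeq1/\ep$. By Lemma~\ref{radius}(d), $\tau(z_0)\approx1$, and thus $z_0$ is nondegenerate.

In its chart, Proposition~\ref{poly}(b) gives $|q(0,\ep)|\approx e^{\psi'(0,\ep)}/\ep$. By \eqref{mono} and \eqref{notwist},
$$|q(0,d)|\succeq e^{\psi'(0,d)}/\ep.$$
On the other hand, \eqref{U} gives $|q(0,d)|\preceq1/U(0,d)\approx e^{\psi'(0,d)}/d$. This is impossible, because $d\gg\ep$.

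Combining the two steps, we have $\|DG\|\lesssim(\delta')^{-s}$ on $\O'$ for some $s<1$. By the Hardy--Littlewood lemma, $G$ is H\"older continuous. By symmetry, so is $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{holder}, $F$ extends continuously to $\ov\O$. Apply Theorem~\ref{cont}.
\end{proof}

\end{document}
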